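\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Alt}{{\textstyle\bigwedge^{2}}}
\newcommand{\cU}{\mathcal{U}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{notation}{Notation}
\newtheorem*{introA}{Proposition \ref{correlation}}
\newtheorem*{introB}{Theorem \ref{main}}
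\newtheorem*{introC}{Corollary \ref{twosided}}

\begin{document}
\title[Fourier coefficients of orthogonal cusp forms]{Fourier Coefficients of Orthogonal Cusp Forms:\\ a Saving Linear in the Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the growth of the Fourier coefficients $A(\lambda)$ of Hecke cusp forms of weight $k$ for orthogonal groups of signature $(2,n+2)$. The Maass lifts show that no bound valid for all cusp forms can save more than $1/2$ over Hecke's exponent $k/2$. We prove that a form which is tempered at a single prime satisfies $A(\lambda)\ll Q(\lambda)^{k/2-(n-22)/64}$ for all $\lambda$. This saving has the same order as the conjectured one, $(n+2)/4$. More generally, we determine the optimal saving of every eigenform, up to absolute constants, from one Euler factor of its standard $L$-function. The main tool is an estimate for fourfold correlations of a bounded function under a $p$-adic orthogonal group, with an exponent which grows with the rank. As an application, the above bound holds unconditionally for almost all eigenforms of large weight.
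\end{abstract}
\maketitle

\section{Introduction}
One of the first applications of the Dirichlet series $\sum_{N}\langle\phi_N,\psi_N\rangle N^{-s}$ of Kohnen and Skoruppa \cite{KS} was to the Fourier coefficients $A(T)$ of a Siegel cusp form of degree two and weight $k$. Let us call $\delta$ a \emph{saving} if $A(T)\ll(\det T)^{k/2-\delta+\epsilon}$. Kitaoka \cite{Kit} had obtained the saving $1/4$. Kohnen \cite{Koh} used the analytic properties of the Dirichlet series to bound the Fourier-Jacobi coefficients $\phi_N$, and reached $13/36$. Wang and Yi \cite{WY} recently improved this to $5/12$. The conjecture of Resnikoff and Salda\~na \cite{RS}, in its corrected form, predicts $3/4$ for forms orthogonal to the Maass space.

There is a barrier at $1/2$. This is the exact saving of a Maass lift, and it is all that the conjectured bound for $\langle\phi_N,\phi_N\rangle$ would give. It is also the saving obtained for non-lifts by Comtat, Marzec-Ballesteros and Saha \cite{CMS} under the Generalised Riemann Hypothesis. Wang and Yi ask whether one can pass $1/2$ for non-lifts even under that hypothesis.

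Psyroukis \cite{Psy1,Psy2} has studied the Dirichlet series for orthogonal groups of signature $(2,n+2)$, where $n=1$ is the Siegel case. Under conditions on the lattice, he obtains its meromorphic continuation and relates it to the standard $L$-function. For these groups the gap described above is much wider. The analogue of the Resnikoff--Salda\~na conjecture, namely that each coefficient of a tempered eigenform is bounded by roughly the root mean square, is the saving $(n+2)/4$. The Maass lifts, however, never save more than $1/2$ (Remark \ref{maass}). Hence no argument which applies to all cusp forms can go further, whether it uses Fourier-Jacobi coefficients, Poincar\'e series or the spectral gap of the modular variety.

In this paper, we pass this barrier for large $n$ and obtain a saving of the conjectured order. We know of no earlier saving greater than $1/2$ for any non-zero cusp form on these groups.

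We now describe the results. Let $S$ be any even positive definite matrix of rank $n$, and let $\Gamma_S$ be the corresponding modular group of signature $(2,n+2)$, as in Section \ref{prelim}. Let
\[
F(Z)=\sum_{\lambda}A(\lambda)e((\lambda,Z))
\]
be a cusp form of weight $k$ for $\Gamma_S$. Here $\lambda$ runs over the vectors in the positive cone of a Lorentzian lattice with quadratic form $Q$. We write $\delta(F)$ for the supremum of all $\delta$ such that $A(\lambda)\ll Q(\lambda)^{k/2-\delta}$. Suppose that $F$ is a Hecke eigenform at one prime $p\nmid2\det S$, and let $p^{\nu_p(F)}$ be the largest absolute value of its Satake parameters and their inverses. Thus the rightmost poles of the $p$-factor of the standard $L$-function lie on $\mathrm{Re}(s)=\nu_p(F)$, and $F$ is tempered at $p$ exactly when $\nu_p(F)=0$. We put
\[
r_p(F):=\frac{n+2}{2}-\nu_p(F).
\]

The first step is a statement in $p$-adic dynamics. We lift $F$ to a bounded function $\varphi$ on a probability space on which the $p$-adic orthogonal group acts. Let $T_x$ denote the translations in this group. The quantity $M_{4m}(\varphi)$ below is a sum of matrix coefficients, and it is finite if $r_p(F)>4m-1$ (Proposition \ref{summable}).

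\begin{introA}
Let $m\geq1$, let $U_1$ be a primitive totally isotropic $\Z_p$-lattice of translations of rank $4m+1$, and let $R$ be a power of $p^m$. Then
\[
\E_{x\in R^{-1}U_1}\ \E_{y\in R^{-2}U_1}\int(T_{x+y}\varphi)\,\overline{T_x\varphi}\ \overline{T_y\varphi}\ \varphi\ \leq\ 6\,\|\varphi\|_\infty^2\,M_{4m}(\varphi)\,R^{-2m}.
\]
\end{introA}

The integral is a matrix coefficient of the product $(T_x\varphi)\overline{\varphi}$. The difficulty is that such a product need not be tempered when $\varphi$ is. General results on multiple mixing, such as \cite{BEG}, use the spectral gap of the whole space, which does not grow with $n$. We instead replace the average over $y$ by an average over much smaller unipotent elements $u$ of large rank. We then read the same integral as a matrix coefficient of $(u\varphi)\overline{\varphi}$. There is a large unipotent group which fixes $u\varphi$ but not $\varphi$, so that along this group the product has the same frequencies as $\overline{\varphi}$. This is where the hypothesis on $\varphi$ enters.

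The second step converts this into a fourth moment bound for Hecke operators twisted by additive characters (Proposition \ref{twisted}). These operators pick out Fourier coefficients, and we arrive at our main result.

\begin{introB}
Let $m\geq2$ be an integer with $n\geq8m+2$. Let $F\in S_k(\Gamma_S)$ be an eigenform at a prime $p\nmid2\det S$ with $r_p(F)>4m-1$. Then, for all $\lambda$,
\[
A(\lambda)\ll_{F,p}Q(\lambda)^{\frac k2-\frac{(2m-3)n}{16n+8}}.
\]
\end{introB}

The dependence on $r_p(F)$ has the correct order of magnitude.

\begin{introC}
Let $F\in S_k(\Gamma_S)$ be an eigenform at a prime $p\nmid2\det S$. Then
\[
\frac{r_p(F)}{32}-\frac12\ \leq\ \delta(F)\ \leq\ \frac{r_p(F)}{2}.
\]
If $\nu_p(F)<3$, in particular if $F$ is tempered at $p$, then $A(\lambda)\ll_{F,p}Q(\lambda)^{k/2-(n-22)/64}$, and $\delta(F)>1/2$ as soon as $n\geq50$.
\end{introC}

For a tempered form the upper bound $r_p(F)/2$ is the conjectured saving $(n+2)/4$. We fall short of it by a factor of about $16$, and we do not pass $1/2$ for small $n$. In particular, the question for Siegel forms of degree two remains open. As an application, we show that for every $S$ the condition $\nu_p(F)<3$, and hence the last assertion of the Corollary, holds for a proportion of eigenforms tending to $1$ as the even weight grows (Theorem \ref{almostall}).

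Several of the ideas we use come from earlier work. Bounding a twisted unipotent average by differencing goes back to Bourgain \cite{Bou} and, for automorphic periods, to Venkatesh \cite{Ven}. The averages in Proposition \ref{correlation} are of the type introduced by Gowers \cite{Gow}. Measuring a representation by the ranks of its unipotent frequencies is due to Howe \cite{How} and Li \cite{Li}, and it was applied to Hecke eigenvalues in \cite{DHL}. We do not need the classification of representations of low rank, nor that of automorphic representations.

The paper is organised as follows. Section \ref{prelim} contains the definitions and two elementary Lemmas. In Section \ref{hecke} we pass to the $p$-adic group and bound the matrix coefficients of $\varphi$. The correlation estimate is proved in Section \ref{corr} and applied to twisted Hecke operators in Section \ref{twist}. Section \ref{growth} gives the main Theorem and its converse, and Section \ref{large} treats forms of large weight.

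\begin{notation}
We write $e(z):=e^{2\pi iz}$. The symbol $\E$ denotes the average with respect to normalised Haar measure. The character $\psi$ of $\Q_p$ is the one with $\psi(x)=e(x)$ for $x\in\Z[1/p]$; its kernel is $\Z_p$. A sublattice is primitive if it is a direct summand. Implied constants may depend on $S$, $F$, $p$ and $m$.
\end{notation}

\section{Preliminaries}\label{prelim}
We use the setting of \cite{Psy2}, without assuming that the lattice is maximal. Let
\[
S_0:=\begin{pmatrix}&&1\\&-S&\\1&&\end{pmatrix},\qquad S_1:=\begin{pmatrix}&&1\\&S_0&\\1&&\end{pmatrix},
\]
and put $(x,y):=x^tS_1y$ and $Q(x):=(x,x)/2$. We write
\[
L_1:=\Z^{n+4}=\Z e_+\oplus L_0\oplus\Z e_-,
\]
where $e_+$ and $e_-$ are the first and last basis vectors. The lattice $L_0$ has signature $(1,n+1)$, and $L_0^*$ denotes its dual. Let $\mathcal P_S$ be the component of $\{Y\in L_0\otimes\R\mid Q(Y)>0\}$ containing $(1,0,\dots,0,1)^t$, and let $\mathcal H_S:=L_0\otimes\R+i\mathcal P_S$. Let $G:=\SO(S_1)$. The identity component $G^0_\R$ acts on $\mathcal H_S$ by
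\[
g\big(-Q(Z)e_++Z+e_-\big)=j(g,Z)\big(-Q(g\langle Z\rangle)e_++g\langle Z\rangle+e_-\big),
\]
and preserves the measure $\mathrm d^*Z:=Q(Y)^{-n-2}\mathrm dX\mathrm dY$, where $Z=X+iY$. Let $\Gamma_S$ be the stabiliser of $L_1$ in $G^0_\R$, and let $\Gamma^+(L_0)\subset\Gamma_S$ be the subgroup fixing $e_+$ and $e_-$.

\begin{defn}
A cusp form of weight $k>0$ is a holomorphic function $F$ on $\mathcal H_S$ such that $F(\gamma\langle Z\rangle)=j(\gamma,Z)^kF(Z)$ for $\gamma\in\Gamma_S$ and $Q(Y)^{k/2}|F(Z)|$ is bounded. The space of these is $S_k(\Gamma_S)$. We write
\[
F(Z)=\sum_{\lambda\in L_0^*\cap\mathcal P_S}A(\lambda)e((\lambda,Z)),\qquad\delta(F):=\sup\{\delta\mid A(\lambda)\ll_\delta Q(\lambda)^{k/2-\delta}\}.
\]
\end{defn}

We have $A(h\lambda)=A(\lambda)$ for $h\in\Gamma^+(L_0)$, and Hecke's bound $A(\lambda)\ll Q(\lambda)^{k/2}$.

\begin{remark}\label{maass}
Let $F\neq0$ be in the Maass space \cite{Kri}, let $n\geq3$, and choose $\lambda=(l,\mu,1)$ with $A(\lambda)\neq0$. For a prime $d$, the Maass relation gives $A(d\lambda)=d^{k-1}A(\lambda)+A((d^2l,d\mu,1))$. The last term is a coefficient of the first Fourier-Jacobi coefficient, so it is $O(d^{k-n/2})$ by Hecke's bound in weight $k-n/2$. Hence $\delta(F)\leq1/2$.
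\end{remark}

For an isotropic vector $f$ and $x\perp f$, the Eichler transformation is
\[
E(f,x)v:=v+(v,f)x-(v,x)f-Q(x)(v,f)f.
\]
It is additive in $x$, and $gE(f,x)g^{-1}=E(gf,gx)$. We put
\[
T_x:=E(e_+,x),\qquad a_t:=\mathrm{diag}(t,1_{n+2},t^{-1}).
\]
Then $T_x\langle Z\rangle=Z+x$, $a_t\langle Z\rangle=tZ$ for $t>0$, and $a_t^{-1}T_xa_t=T_{x/t}$.

Next, suppose that a group acts on the right on a probability space $\Omega$, preserving the measure. We write $(gf)(\omega):=f(\omega g)$. For a bounded function $f$ and commuting elements $g,h$, we define
\[
\Delta_gf:=(gf)\overline f,\qquad I_f(g,h):=\int_\Omega(ghf)\,\overline{gf}\ \overline{hf}\,f.
\]
This integral is a matrix coefficient in two ways:
\begin{equation}\label{cross}
I_f(g,h)=\langle h\Delta_gf,\Delta_gf\rangle=\langle g\Delta_hf,\Delta_hf\rangle.
\end{equation}
All functions below are fixed by an open subgroup. For a compact subgroup $B$, the operator $\Pi_B:=\E_{h\in B}h$ is the orthogonal projection onto the $B$-invariant functions. For closed subgroups $A,B$ of a compact abelian group, \eqref{cross} gives
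\begin{equation}\label{box}
\cU_f(A,B):=\E_{g\in A}\,\E_{h\in B}I_f(g,h)=\E_{g\in A}\|\Pi_B\Delta_gf\|_2^2=\E_{h\in B}\|\Pi_A\Delta_hf\|_2^2.
\end{equation}

\begin{lemma}\label{boxlemma}
$\cU_f(A,B)$ is non-negative and symmetric in $A,B$. For a closed subgroup $B'\subset B$,
\[
\cU_f(A,B)\leq\cU_f(A,B')\leq[B:B']\,\cU_f(A,B).
\]
If $\Omega=A$ with the translation action, then $\cU_f(A,A)=\sum_\chi|\widehat f(\chi)|^4$.
\end{lemma}
\begin{proof}
The first inequality follows from the third expression in \eqref{box}, because $\Pi_B\leq\Pi_{B'}$. The second follows from the fourth expression, whose terms are non-negative. The last statement is Fourier inversion.
\end{proof}

\begin{lemma}\label{subgroups}
Let $p$ be odd and let $C$ be a finite abelian $p$-group generated by $l$ elements. Then $\sum_H|H|^{-l}\leq2$, where $H$ runs over the subgroups of $C$.
\end{lemma}
\begin{proof}
Embed $C$ in $(\Q_p/\Z_p)^l$. By duality, the sum is at most $\sum_M[\Z_p^l:M]^{-l}$, taken over the subgroups $M$ of finite index. This is the value at $s=l$ of the zeta function $\prod_{i=0}^{l-1}(1-p^{i-s})^{-1}$ of $\Z_p^l$, and $\prod_{i\geq1}(1-3^{-i})^{-1}<2$.
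\end{proof}

\section{Hecke Eigenforms and Matrix Coefficients}\label{hecke}
From now on we fix a prime $p\nmid2\det S$. We put $\Lambda:=L_1\otimes\Z_p$, $\Lambda_0:=L_0\otimes\Z_p$ and $G_p:=G(\Q_p)$, and we let $K$ be the stabiliser of $\Lambda$ in $G_p$. The lattice $\Lambda$ is unimodular, so its Witt index $w$ satisfies $w\geq(n+2)/2$.

Let $\Gamma_p$ be the stabiliser of $L_1\otimes\Z[1/p]$ in $G^0_\R$. It is a lattice in $G_\R^0\times G_p$, and we give
\[
\Omega:=\Gamma_p\backslash(G^0_\R\times G_p)
\]
its invariant probability measure. Let $K_0\subset K$ be the stabiliser of the line through $e_+$ modulo $p$. The element $a_t$ has spinor norm $t$, and it lies in $K_0$ for $t\in\Z_p^\times$ and in $\Gamma_p$ for $t=p$. Strong approximation for the spin group therefore gives $G_p=\Gamma_pK_0=\Gamma_pK$. With $Z_0:=(i,0,\dots,0,i)^t$, we attach to $F\in S_k(\Gamma_S)$ the bounded $K$-invariant function $\varphi=\varphi_F$ on $\Omega$ determined by
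\[
\varphi(g,1):=j(g,Z_0)^{-k}F(g\langle Z_0\rangle).
\]

\begin{defn}
We call $F\neq0$ an eigenform at $p$ if $\varphi$ is an eigenvector of the Hecke algebra of $(G_p,K)$. In this case $\varphi$ generates an irreducible unitary spherical representation $\pi$ of $G_p$. Let $\alpha_1,\dots,\alpha_w$ be its Satake parameters, normalised so that $|\alpha_l|=1$ for tempered $\pi$. We define $\nu_p(F)$ and $r_p(F)$ by
\[
p^{\nu_p(F)}=\max_l|\alpha_l|^{\pm1},\qquad r_p(F)=\frac{n+2}{2}-\nu_p(F).
\]
\end{defn}

Let $a$ belong to a standard split torus and have eigenvalues $p^{\pm b_1},\dots,p^{\pm b_w}$ and otherwise $1$, where $b_1\geq\dots\geq b_w\geq0$. We use the standard bound for spherical functions \cite[Chapter IV]{Mac}:
\begin{equation}\label{spherical}
|\langle a\varphi,\varphi\rangle|\ll p^{\nu_p(F)\sum_lb_l}\,\Xi(a)\ll_\epsilon p^{\sum_lb_l\left(\nu_p(F)+\epsilon-\frac{n+4}{2}+l\right)}.
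\end{equation}
Here $\Xi$ is Harish-Chandra's function, and the second inequality is his estimate for it. The first follows from the integral formula for the spherical function, as the Iwasawa components of $KaK$ lie in the convex hull of the Weyl orbit of $a$.

Let now $U\subset\Lambda$ be a primitive totally isotropic sublattice of rank $s<w$, and let $W:=U\otimes\Q_p$. We choose a totally isotropic $U^*\subset\Lambda$ dual to $U$ and put $W^*:=U^*\otimes\Q_p$. We embed $\GL(W)\subset\SO(W\oplus W^*)\subset G_p$, acting trivially on the orthogonal complement. An element $B\in\Alt W$ acts linearly by $(f\wedge x)v:=(v,f)x-(v,x)f$, and
\[
u:\Alt W\longrightarrow G_p,\qquad u(B):=1+B,
\]
is a homomorphism. It satisfies $u(f\wedge x)=E(f,x)$, $u(\Alt U)\subset K$ and $gu(B)g^{-1}=u(gB)$ for $g\in\GL(W)$. We measure the size of $B$ by the lattice
\[
D_B:=U+B(U^*)\subset W.
\]

\begin{lemma}\label{cartan}
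For $B\in\Alt W$ we can write $u(B)=g_1ag_2$, where $g_1,g_2\in K\cap\SO(W\oplus W^*)$ and $a\in\GL(W)$ is diagonal in a basis of $U$, with $aU=D_B$.
\end{lemma}
\begin{proof}
In a suitable basis of $U$ we have $B=\sum_lc_l\,f_{2l-1}\wedge f_{2l}$, so we may assume that $B=c\,f_1\wedge f_2$. If $c\in\Z_p$, we take $a=1$. Otherwise we use the root subgroup $\SL_2$ in which $\left(\begin{smallmatrix}1&c\\0&1\end{smallmatrix}\right)$ corresponds to $u(B)$. Its element $\mathrm{diag}(c,c^{-1})$ multiplies both $f_1$ and $f_2$ by $c$. The two matrices lie in the same $\SL_2(\Z_p)$-double coset.
\end{proof}

For any bounded $K$-invariant function $\varphi$ we define
\[
M_s(\varphi):=\sum_{B\in\wedge^2W/\wedge^2U}|\langle u(B)\varphi,\varphi\rangle|.
\]
This depends only on the rank $s$ of $U$, by Witt's theorem.

\begin{proposition}\label{summable}
If $F$ is an eigenform at $p$ with $r_p(F)>s-1$, then $M_s(\varphi_F)<\infty$.
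\end{proposition}
\begin{proof}
We count the $B$ with $D_B/U\cong\bigoplus_l\Z/p^{b_l}$, where $b_1\geq\dots\geq b_s\geq0$. The number of lattices $D\supset U$ of this type is the degree of a Hecke operator for $\GL_s$, and is $O(p^{\sum_lb_l(s+1-2l)})$. In a basis adapted to $D$, the condition $B(U^*)\subset D$ forces the entry $(i,l)$ of the alternating matrix $B$ to lie in $p^{-b_l}\Z_p$ for $i<l$. This leaves $p^{\sum_lb_l(l-1)}$ classes. So there are $O(p^{\sum_lb_l(s-l)})$ such $B$ in total. By Lemma \ref{cartan} and \eqref{spherical}, they contribute
\[
\ll_\epsilon p^{(s-1-r_p(F)+\epsilon)\sum_lb_l},
\]
which is summable over the $b_l$ for small $\epsilon$.
\end{proof}

\section{The Correlation Estimate}\label{corr}
In this Section, $\Omega$ may be any probability space with a measure-preserving action of $G_p$, and $\varphi$ any bounded $K$-invariant function on it. We write $I:=I_\varphi$.

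\begin{proposition}\label{correlation}
Let $m\geq1$, let $U_1\subset\Lambda_0$ be a primitive totally isotropic sublattice of rank $4m+1$, and let $R$ be a power of $p^m$. Then
\[
\E_{x\in R^{-1}U_1}\ \E_{y\in R^{-2}U_1}I(T_x,T_y)\leq6\,\|\varphi\|_\infty^2\,M_{4m}(\varphi)\,R^{-2m}.
\]
\end{proposition}

We prove this through three Lemmas. Put $s:=4m$ and write $R=P^m$, where $P$ is a power of $p$. We fix a non-zero $x\in R^{-1}U_1$ and write
\[
x=p^iR^{-1}x_0,\qquad U_1=\Z_px_0\oplus U,\qquad U':=\Z_pe_+\oplus\Z_px_0\oplus U,
\]
with $i\geq0$ and $x_0$ primitive. The lattices $U$ and $U'$ are primitive and totally isotropic, of ranks $s$ and $s+2$. Let $W$ and $W'$ be their spans. We choose a dual of $U'$, and we take for $U^*$ the part of it orthogonal to $e_+$ and $x_0$. Then $T_x=u(e_+\wedge x)$ commutes with $\SO(W\oplus W^*)$. For $v,v'\in U$, let $\sigma(v,v')\in\GL(U')\subset K$ be the element which fixes $U$ pointwise and sends
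\[
e_+\longmapsto e_++v,\qquad x_0\longmapsto x_0+v'.
\]

If $f\in L^2(\Omega)$ is fixed by $u(\Alt U')$, Bochner's theorem gives a finite positive measure $\mu_f$ on the alternating forms $\beta:U'\times U'\to\Z_p$ such that
\[
\langle u(B)f,f\rangle=\int\psi(\beta(B))\,\mathrm d\mu_f(\beta),\qquad B\in\Alt W'.
\]
For such a form $\beta$ and a lattice $D$ with $U\subset D\subset W$, we put
\[
d(\beta,D):=\big[D:\{z\in D\mid\beta(z,U)\subset\Z_p\}\big].
\]
This index increases with $D$, and orthogonality of characters gives
\begin{equation}\label{d1}
\E_{z\in D}\,\E_{v\in U}\psi(\beta(z,v))=d(\beta,D)^{-1}.
\end{equation}
Let $p^{c_1},\dots,p^{c_s}$, with $0\leq c_l\leq\infty$, be the elementary divisors of $\beta$ restricted to $U$. For $j\geq0$ we have $d(\beta,p^{-j}U)=\prod_l\max(1,p^{j-c_l})$. It follows that
\begin{equation}\label{d2}
d(\beta,R^{-1}U)\geq d(\beta,P^{-1}U)^m.
\end{equation}
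Finally, $\E_B$ denotes the average over the random element
\begin{equation}\label{randomB}
B=P^{-1}\sum_{l=1}^mv_l\wedge v_l',
\end{equation}
where $v_1,v_1',\dots,v_m,v_m'$ are independent and uniformly distributed in $U$.

The first Lemma exchanges translations with a large denominator for elements of large rank with a small denominator.

\begin{lemma}\label{step1}
We have $\displaystyle\E_{y\in R^{-2}U_1}I(T_x,T_y)\leq\E_BI(T_x,u(B))$.
\end{lemma}
\begin{proof}
Let $f:=\Delta_{T_x}\varphi$, which is fixed by $u(\Alt U')$. By \eqref{cross}, the left hand side is the squared norm of a projection of $f$. It can only increase if we restrict $y$ to $R^{-2}U$. For $v\in RU$ we have $v\wedge x\in\Alt U'$, and so
\[
\sigma(v,0)T_x\varphi=u((e_++v)\wedge x)\varphi=T_x\varphi.
\]
Thus $\sigma(v,0)$ fixes $f$, and $\langle T_yf,f\rangle=\langle u((e_++v)\wedge y)f,f\rangle$ for $y\in W$. Averaging over $v$, we obtain
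\[
\E_{y\in R^{-2}U}\langle T_yf,f\rangle=\int\E_{y\in R^{-2}U}\Big(\psi(\beta(e_+,y))\E_{v\in RU}\psi(\beta(v,y))\Big)\mathrm d\mu_f(\beta)\leq\int d(\beta,R^{-1}U)^{-1}\mathrm d\mu_f(\beta).
\]
Indeed, the average over $v$ is the indicator function of the condition $\beta(Ry,U)\subset\Z_p$. By \eqref{d2} and \eqref{d1},
\[
d(\beta,R^{-1}U)^{-1}\leq d(\beta,P^{-1}U)^{-m}=\E_B\psi(\beta(B)).
\]
The integral of the right hand side is $\E_B\langle u(B)f,f\rangle=\E_BI(T_x,u(B))$.
\end{proof}

In the second Lemma we use the other half of \eqref{cross}.

\begin{lemma}\label{step2}
For every $B$ of the form \eqref{randomB},
\[
|I(T_x,u(B))|\leq2p^{is}\,\|\varphi\|_\infty^2\,M_s(\varphi)\,[D_B:U]^{-m}.
\]
\end{lemma}
\begin{proof}
Put $D:=D_B$, so that $U\subset D\subset P^{-1}U$. Write $u(B)=g_1ag_2$ as in Lemma \ref{cartan}, and let
\[
f:=\Delta_a\varphi=(a\varphi)\overline\varphi.
\]
Then $\Delta_{u(B)}\varphi=g_1f$, and $g_1$ commutes with $T_x$. Hence $I(T_x,u(B))=\langle T_xf,f\rangle$ by \eqref{cross}.

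The element $a$ fixes $e_+$ and $x_0$, and $a^{-1}U\subset U$. Therefore $a^{-1}u(\Alt U')a\subset K$ and $a^{-1}\sigma(v,v')a=\sigma(a^{-1}v,a^{-1}v')\in K$ for $v,v'\in U$. So $f$ is fixed by $u(\Alt U')$ and by all the $\sigma(v,v')$. Conjugating $T_x$ by the latter gives
\[
\langle T_xf,f\rangle=\int\E_{v,v'\in U}\psi\big(p^iR^{-1}\beta(e_++v,x_0+v')\big)\,\mathrm d\mu_f(\beta).
\]
The average over $v'$ vanishes unless $p^i\beta(e_++v,U)\subset R\Z_p$. The set of such $v$ is empty or a coset of $\{v\in U\mid p^i\beta(v,U)\subset R\Z_p\}$. This subgroup has measure
\[
\prod_{l=1}^s\min(1,p^{i+c_l}R^{-1})\leq p^{is}d(\beta,R^{-1}U)^{-1}\leq p^{is}d(\beta,D)^{-m},
\]
by \eqref{d2} and the inclusion $D\subset P^{-1}U$.

For $z=(z_1,\dots,z_m)\in D^m$, let $C_z:=\sum_lz_l\wedge U$. This is a compact subgroup of $\Alt W$, and we write $\Pi_z$ for the average over $u(C_z)$. By \eqref{d1}, we have $d(\beta,D)^{-m}=\E_z\E_{C\in C_z}\psi(\beta(C))$. Hence
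\[
|I(T_x,u(B))|\leq p^{is}\E_{z\in D^m}\|\Pi_zf\|_2^2.
\]
Since $a^{-1}D=U$, we have $a^{-1}C_z\subset\Alt U$, so $u(C_z)$ fixes $a\varphi$. Consequently $\Pi_zf=(a\varphi)\overline{\Pi_z\varphi}$, and
\[
\|\Pi_zf\|_2^2\leq\|\varphi\|_\infty^2\E_{C\in C_z}\langle u(C)\varphi,\varphi\rangle\leq\frac{\|\varphi\|_\infty^2\,M_s(\varphi)}{[C_z+\Alt U:\Alt U]}.
\]

Let $H_z\subset D/U$ be the subgroup generated by $z_1,\dots,z_m$. There is a basis $f_1,\dots,f_s$ of $U$ such that $H_z$ is generated by vectors $p^{-h_l}f_l$ with $1\leq l\leq m$ and $h_l\geq0$. Then $C_z+\Alt U$ contains $p^{-h_l}f_l\wedge f_j$ whenever $l\leq m<j$. So the index above is at least $|H_z|^{s-m}=|H_z|^{3m}$. A given subgroup $H$ equals $H_z$ with probability at most $(|H|/[D:U])^m$. Therefore
\[
\E_{z\in D^m}|H_z|^{-3m}\leq[D:U]^{-m}\sum_{H\subset D/U}|H|^{-2m}.
\]
Now $D/U$ is a subgroup of the group generated by the $2m$ vectors $P^{-1}v_l$, $P^{-1}v_l'$. By Lemma \ref{subgroups}, the last sum is at most $2$.
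\end{proof}

The third Lemma shows that degenerate values of $B$ are rare enough to be harmless.

\begin{lemma}\label{step3}
We have $\displaystyle\E_B\,[D_B:U]^{-m}\leq2P^{-2m^2}$.
\end{lemma}
\begin{proof}
Let $V$ be the $s\times2m$ matrix over $\Z/P$ with columns $v_1,v_1',\dots,v_m,v_m'$. It is uniformly distributed. The index $[D_B:U]$ is the order of the image of $VJV^t$, where $J$ is a fixed invertible alternating matrix. The images of $V$ and of $V^t$ both have order $P^{2m}/|\ker V|$. Hence
\[
[D_B:U]\geq P^{2m}|\ker V|^{-2}.
\]
A subgroup $H\subset(\Z/P)^{2m}$ lies in $\ker V$ with probability $|H|^{-s}$. We sort the $2m$-tuples of elements of $\ker V$ by the subgroup they generate, and obtain
\[
\E|\ker V|^{2m}\leq\sum_H|H|^{2m-s}=\sum_H|H|^{-2m}\leq2
\]
from Lemma \ref{subgroups}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{correlation}]
As $P^{2m^2}=R^{2m}$, the three Lemmas give
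\[
\E_{y\in R^{-2}U_1}I(T_x,T_y)\leq4p^{is}\,\|\varphi\|_\infty^2\,M_s(\varphi)\,R^{-2m}.
\]
Since $U_1$ has rank $s+1$, the $x\in R^{-1}U_1$ with a given value of $i$ have measure at most $p^{-i(s+1)}$. The result follows from $\sum_{i\geq0}p^{-i}\leq3/2$.
\end{proof}

\section{Twisted Hecke Operators}\label{twist}
We now introduce the operators which detect Fourier coefficients. Proposition \ref{correlation} controls an integral over all of $\Omega$, whereas a Fourier coefficient only sees a small part of each $K$-orbit. We therefore need a bound which is uniform along $K$-orbits.

\begin{defn}
Let $t$ be a power of $p$ and $\xi\in\Lambda_0/t\Lambda_0$. For a $K$-invariant function $\varphi$, we put
\[
(H_{t,\xi}\varphi)(\omega):=\E_{X\in\Lambda_0}\varphi(\omega T_Xa_t)\,\psi\big((\xi,X)/t\big),\qquad\mathcal M_t(\omega):=\max_{g\in K}\sum_\xi|(H_{t,\xi}\varphi)(\omega g)|^4.
\]
\end{defn}

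\begin{proposition}\label{twisted}
Let $\Omega$ and $\varphi$ be as in Section \ref{corr}. Suppose that $n\geq8m+2$, and let $t>1$ be a power of $p^{2m}$. Then
\[
\int_\Omega\mathcal M_t\ll_{n,p}\|\varphi\|_\infty^2\,M_{4m}(\varphi)\,t^{3/2-m}.
\]
\end{proposition}
\begin{proof}
Write $t=R^2$. The Witt index of $\Lambda_0$ is $w-1\geq4m+1$, so we may choose $U_1$ as in Proposition \ref{correlation}. Fix $\omega\in\Omega$ and consider the functions
\[
\Phi(X):=\varphi(\omega T_Xa_t)\quad(X\in\Lambda_0),\qquad\Phi_g(v):=\varphi(\omega gT_va_t)\quad(v\in U_1,\ g\in K).
\]
Both are periodic modulo $t$, and we let $\Lambda_0$ and $U_1$ act on themselves by translation. We claim that
\begin{equation}\label{claim}
\sum_\xi|(H_{t,\xi}\varphi)(\omega)|^4=\cU_\Phi(\Lambda_0,\Lambda_0)\ll_{n,p}R^3\E_{g\in K}\cU_{\Phi_g}(RU_1,U_1).
\end{equation}
The equality is Lemma \ref{boxlemma}.

Let $\pr:\Lambda\to\Lambda_0$ be the orthogonal projection. Suppose that $g\in K$ and that $(ge_-,e_+)$ is a unit, and put $X:=\pr(ge_-)/(ge_-,e_+)$. Then $g_1:=T_X^{-1}g$ stabilises the line through $e_-$, and hence $a_t^{-1}g_1a_t\in K$. So $\varphi(\omega ga_t)=\Phi(X)$. Now take $g\in K_0$. For $v\in U_1$ we have $T_ve_-=e_-+v$, and $c(v):=(g(e_-+v),e_+)$ is a unit. Therefore
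\begin{equation}\label{chart}
\Phi_g(v)=\Phi(X_g(v)),\qquad X_g(v):=c(v)^{-1}\pr(g(e_-+v)).
\end{equation}
Consider the $\Z_p$-modules
\[
B_g:=\{y\in U_1\mid(gy,e_+)\in t\Z_p\},\qquad A_g:=B_g\cap RU_1.
\]
They satisfy $[U_1:B_g]\leq R^2$ and $[RU_1:A_g]\leq R$. The map $X_g$ is affine along $B_g$:
\begin{equation}\label{affine}
X_g(v+y)\equiv X_g(v)+c(v)^{-1}\pr(gy)\pmod{t\Lambda_0}\qquad(y\in B_g).
\end{equation}
Replace $g$ by $T_{X'}g\in K_0$, where $X'\in\Lambda_0$. This does not change $c$, $A_g$, $B_g$, or the class of $\pr(gy)$ modulo $t$ for $y\in B_g$, and it adds $X'$ to $X_g(v)$. The modules $\pr(gA_g)$ and $\pr(gB_g)$ are stable under the unit $c(v)^{-1}$. So \eqref{chart}, \eqref{affine} and Lemma \ref{boxlemma} give
\[
\E_{X'\in\Lambda_0}\cU_{\Phi_{T_{X'}g}}(A_g,B_g)=\cU_\Phi\big(\pr(gA_g),\pr(gB_g)\big)\geq\cU_\Phi(\Lambda_0,\Lambda_0).
\]
We average over $g\in K_0$ and apply the other inequality of Lemma \ref{boxlemma} in both variables:
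\[
\cU_\Phi(\Lambda_0,\Lambda_0)\leq\E_{g\in K_0}\cU_{\Phi_g}(A_g,B_g)\leq R^3\,[K:K_0]\E_{g\in K}\cU_{\Phi_g}(RU_1,U_1).
\]
This proves \eqref{claim}.

The right hand side of \eqref{claim} is a $K$-invariant function of $\omega$, so it also bounds $\mathcal M_t(\omega)$. We have $\Phi_g(v)=\varphi(\omega ga_tT_{v/t})$, and the action preserves the measure. Hence
\[
\int_\Omega\cU_{\Phi_g}(RU_1,U_1)\,\mathrm d\omega=\E_{x\in R^{-1}U_1}\ \E_{y\in R^{-2}U_1}I_\varphi(T_x,T_y)
\]
for every $g\in K$. Proposition \ref{correlation} completes the proof.
\end{proof}

We return to $\varphi=\varphi_F$. For $Z=X+iY\in\mathcal H_S$, choose $g_Z\in G^0_\R$ with $g_Z\langle Z_0\rangle=Z$ and $j(g_Z,Z_0)=Q(Y)^{-1/2}$. Since $p\nmid\det S$, we may identify $\Lambda_0/t\Lambda_0$ with $L_0^*/tL_0^*$.

\begin{lemma}\label{expansion}
We have
\[
(H_{t,\xi}\varphi)(g_Z,1)=t^{-k}Q(Y)^{k/2}\sum_{\mu\equiv\xi\ (\mathrm{mod}\ tL_0^*)}A(\mu)\,e((\mu,Z)/t).
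\]
\end{lemma}
\begin{proof}
The average defining $H_{t,\xi}$ may be taken over $x\in L_0/tL_0$. For $x\in L_0$ we have $T_xa_t\in\Gamma_p$, and so
\[
\varphi(g_Z,T_xa_t)=\varphi(a_t^{-1}T_{-x}g_Z,1)=t^{-k}Q(Y)^{k/2}F((Z-x)/t).
\]
Now insert the Fourier expansion and average against $e((\xi,x)/t)$.
\end{proof}

\section{Growth of the Fourier Coefficients}\label{growth}
In this Section we prove the main Theorem. The direction of $\lambda$ may approach a cusp of $\Gamma^+(L_0)$, and we begin with a Lemma which deals with this.

Fix $\lambda\in L_0^*\cap\mathcal P_S$ and put $Y_0:=\lambda/Q(\lambda)^{1/2}$. The majorant of $S_0$ at $Y_0$ is $|x|^2:=(x,Y_0)^2-(x,x)$. Let $\ell$ be the length of a shortest non-zero vector of $L_0$ in this norm, and let $\eta:=1+\ell^{-1}$. We define
\[
\mathcal N:=\{Y\in\mathcal P_S\mid1\leq Q(Y)\leq2,\ (Y,Y_0)\leq3\},\qquad\mathcal B:=[0,1)^{n+2}+i\mathcal N,
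\]
\[
\Sigma:=\{h\in\Gamma^+(L_0)\mid h\mathcal N\cap\mathcal N\neq\emptyset\}.
\]
As $\lambda$ varies, the sets $\mathcal N$ are the translates of one compact set under the real orthogonal group of $S_0$. In particular, the volume of $\mathcal B$ is a positive constant.

\begin{lemma}\label{geometry}
Uniformly in $\lambda$, we have $|\Sigma|\gg\eta^n$, and every $\Gamma_S$-orbit meets $\mathcal B$ in $O(\eta|\Sigma|)$ points.
\end{lemma}
\begin{proof}
We have $|(x,x')|\leq|x||x'|$, and $L_0$ is integral. So the vectors of $L_0$ of length less than $1$ span a totally isotropic space, which has dimension at most $1$. Hence the second successive minimum is at least $1$, and any ball of bounded radius contains $O(\eta)$ points of $L_0$.

The first statement is trivial if $\ell\geq1$. Otherwise, a shortest vector $f$ is isotropic and $|(f,Y_0)|=\ell$. The lattice $(L_0\cap f^\perp)/\Z f$ is integral and negative definite of rank $n$, with determinant at most $\det S$ in absolute value. It therefore contains $\gg\ell^{-n}$ vectors $x$ with $|Q(x)|\leq\ell^{-2}$. These give distinct elements $E(f,x)\in\Gamma^+(L_0)$, and
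\[
(E(f,x)Y_0,Y_0)=2+|Q(x)|\ell^2\leq3.
\]
So they all lie in $\Sigma$.

For the second statement, let $Z=X+iY\in\mathcal B$. The majorant of $S_1$ at $Z$ satisfies
\[
|\alpha e_++x+\alpha'e_-|_Z^2\asymp\big(\alpha+(x,X)-\alpha'Q(X)\big)^2+|x-\alpha'X|^2+\alpha'^2.
\]
If $\gamma\in\Gamma_S$ and $\gamma\langle Z\rangle\in\mathcal B$, then $|\gamma^{-1}e_+|_Z=|e_+|_{\gamma\langle Z\rangle}\ll1$. Choosing $\alpha'$, $x$ and $\alpha$ in this order, we find $O(\eta)$ possibilities for $\gamma^{-1}e_+$. Two elements $\gamma$ with the same $\gamma^{-1}e_+$ differ on the left by some $T_xh$, with $x\in L_0$ and $h\in\Gamma^+(L_0)$. If both send $Z$ into $\mathcal B$, then $h\in\Sigma$, and $h$ determines $x$.
\end{proof}

\begin{theorem}\label{main}
Let $m\geq2$ be an integer with $n\geq8m+2$. Let $F\in S_k(\Gamma_S)$ be an eigenform at a prime $p\nmid2\det S$ with $r_p(F)>4m-1$. Then, for all $\lambda\in L_0^*\cap\mathcal P_S$,
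\[
A(\lambda)\ll_{F,p}Q(\lambda)^{\frac k2-\frac{(2m-3)n}{16n+8}}.
\]
\end{theorem}
\begin{proof}
Since $Q(\lambda)\gg1$, we can choose a power $t>1$ of $p^{2m}$ with $t\asymp Q(\lambda)^{1/2}$. Put $\widetilde A:=t^{-k}|A(\lambda)|$.

The function $\mathcal M_t$ is invariant under $K$ and under the stabiliser of $Z_0$. It is thus a function on $\Gamma_S\backslash\mathcal H_S$. By Propositions \ref{summable} and \ref{twisted} and Lemma \ref{geometry},
\begin{equation}\label{upper}
\int_{\mathcal B}\mathcal M_t(Z)\,\mathrm d^*Z\ll\eta\,|\Sigma|\,t^{3/2-m}.
\end{equation}
Up to the factor $e((\xi,X)/t)$, each sum in Lemma \ref{expansion} is a Fourier series in $X\in\R^{n+2}/L_0$. Its $L^4$-norm is at least its $L^2$-norm, which is at least the $\ell^4$-norm of its coefficients. Summing over $\xi$, we obtain
\begin{equation}\label{lower}
\int_{[0,1)^{n+2}}\mathcal M_t(X+iY)\,\mathrm dX\geq t^{-4k}Q(Y)^{2k}\sum_\mu|A(\mu)|^4e^{-8\pi(\mu,Y)/t}.
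\end{equation}
We keep only the terms $\mu=h\lambda$ with $h\in\Sigma$. These satisfy $A(\mu)=A(\lambda)$ and $(\mu,Y)\ll t$ for $Y\in\mathcal N$. There are $\gg|\Sigma|$ of them, because the stabiliser of $\lambda$ is a finite subgroup of $\GL_{n+2}(\Z)$ and so has bounded order. Hence the right hand side of \eqref{lower} is $\gg|\Sigma|\widetilde A^4$ on $\mathcal N$. Comparing with \eqref{upper} gives
\begin{equation}\label{first}
\widetilde A^4\ll\eta\,t^{3/2-m}.
\end{equation}
On the other hand, Parseval's identity and the boundedness of $Q(Y)^{k/2}|F|$ give
\[
\sum_\mu|A(\mu)|^2e^{-4\pi(\mu,Y_0)/t}=\int_{[0,1)^{n+2}}|F(X+iY_0/t)|^2\,\mathrm dX\ll t^{2k}.
\]
Keeping the same terms, we get $|\Sigma|\widetilde A^2\ll1$, and so $\eta\widetilde A^{2/n}\ll1$ by Lemma \ref{geometry}. Together with \eqref{first}, this shows that $\widetilde A^{4+2/n}\ll t^{3/2-m}$, which is the assertion.
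\end{proof}

In the opposite direction, large Satake parameters force large Fourier coefficients.

\begin{proposition}\label{converse}
If $F\in S_k(\Gamma_S)$ is an eigenform at $p\nmid2\det S$, then $\delta(F)\leq r_p(F)/2$.
\end{proposition}
\begin{proof}
Suppose that $A(\lambda)\ll Q(\lambda)^{k/2-\delta}$, and let $\varphi_j:=H_{p^j,0}\,\varphi\in\pi$. The factorisation $g=T_Xg_1$ in the proof of Proposition \ref{twisted} shows that $\varphi_j=\Pi_{K_0}a_{p^j}\varphi$. So $\varphi_j$ lies in the finite-dimensional space $\pi^{K_0}$. By Lemma \ref{expansion},
\[
\varphi_j(g_Z,1)=Q(Y)^{k/2}\sum_\mu p^{-jk}A(p^j\mu)\,e((\mu,Z)).
\]
Since $G_p=\Gamma_pK_0$, a vector of $\pi^{K_0}$ is determined by its values at the points $(g_Z,1)$. So it is determined by a fixed finite set of Fourier coefficients. It follows that $\|\varphi_j\|_2\ll p^{-2\delta j}$.

Choose a Borel subgroup which stabilises the line through $e_+$. By the Langlands classification \cite{Sil}, in its form for subrepresentations, $\pi$ embeds in the principal series whose inducing character $\chi$ is an anti-dominant conjugate of the Satake parameter. This means that $|\chi(a_p)|=p^{\nu_p(F)}$. Evaluation at the identity is then a linear form $\mathcal L$ on the smooth vectors of $\pi$ with
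\[
\mathcal L(\varphi)\neq0,\qquad\mathcal L(T_Xf)=\mathcal L(f),\qquad\mathcal L(a_pf)=p^{-(n+2)/2}\chi(a_p)\mathcal L(f).
\]
Hence $|\mathcal L(\varphi_j)|=p^{-jr_p(F)}|\mathcal L(\varphi)|$. As $\mathcal L$ is bounded on $\pi^{K_0}$, we conclude that $2\delta\leq r_p(F)$.
\end{proof}

\begin{corollary}\label{twosided}
Let $F\in S_k(\Gamma_S)$ be an eigenform at a prime $p\nmid2\det S$. Then
\[
\frac{r_p(F)}{32}-\frac12\ \leq\ \delta(F)\ \leq\ \frac{r_p(F)}{2}.
\]
If $\nu_p(F)<3$, in particular if $F$ is tempered at $p$, then $A(\lambda)\ll_{F,p}Q(\lambda)^{k/2-(n-22)/64}$, and $\delta(F)>1/2$ as soon as $n\geq50$.
\end{corollary}
\begin{proof}
The upper bound is Proposition \ref{converse}. For $n\geq8m+2$, the saving in Theorem \ref{main} is at least
\[
\frac{2m-3}{16}-\frac1{128}.
\]
Write $r:=r_p(F)$. If $r\leq16$, the lower bound is Hecke's. Otherwise we take $m:=\lfloor(r-2)/4\rfloor$. Then $n\geq2r-2\geq8m+2$ and $2m-3>(r-12)/2$, and the lower bound follows.

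Now let $\nu_p(F)<3$, so that $r>(n-4)/2$. By Hecke's bound we may assume that $n>22$, and we take $m:=\lfloor(n-2)/8\rfloor$. Then $r>4m-1$ and $2m-3\geq(n-21)/4$, which gives the stated exponent. If $n\geq50$, then $m\geq6$, and the saving is at least $9/16-1/128>1/2$.
\end{proof}

\section{Forms of Large Weight}\label{large}
As an application, we show that the hypothesis $\nu_p(F)<3$ is satisfied by almost all eigenforms. We fix $S$ and $p\nmid2\det S$. For even $k$, let $\mathcal E_k$ be an orthonormal basis of $S_k(\Gamma_S)$ consisting of eigenforms at $p$. For $\tau$ in the Hecke algebra of $(G_p,K)$, with $\vol(K)=1$, let $\theta_F(\tau)$ be its eigenvalue on $\varphi_F$. The following is the analogue of the limit formula used by Serre \cite{Ser} for elliptic modular forms.

\begin{proposition}\label{plancherel}
As $k\to\infty$ through even integers, $|\mathcal E_k|^{-1}\sum_{F\in\mathcal E_k}\theta_F(\tau)\longrightarrow\tau(1)$.
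\end{proposition}
\begin{proof}
Let $v_0:=e_++Z_0+e_-$ and $b(g):=(v_0,\overline{v_0})/(gv_0,\overline{v_0})$ for $g\in G_\R^0$. Then $|b(g)|\leq1$, with equality only if $g$ fixes $Z_0$. We use two standard facts. First, for large $k$, the reproducing kernel of $S_k(\Gamma_S)$ is the absolutely convergent Poincar\'e series of the Bergman kernel of $\mathcal H_S$:
\[
\sum_{F\in\mathcal E_k}\varphi_F(g,1)\overline{\varphi_F(h,1)}=c_k\sum_{\gamma\in\Gamma_S}b(h^{-1}\gamma g)^k,
\]
where $c_k>0$ is the formal degree. We normalise $\Gamma_S\backslash G_\R^0$ to have volume $1$. Second, the Hirzebruch--Mumford dimension formula \cite{GHS} reads $|\mathcal E_k|\sim zc_k$ in this normalisation, where $z:=|\Gamma_S\cap\{\pm1\}|$.

Applying $\tau$ in the variable $g$ and setting $h=g$, we get
\[
B_{k,\tau}(g):=\frac1{zc_k}\sum_{F\in\mathcal E_k}\theta_F(\tau)|\varphi_F(g,1)|^2=\frac1z\sum_{\gamma\in\Gamma_p}\tau(\gamma^{-1})\,b(g^{-1}\gamma g)^k.
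\]
For almost every $g$, the only elements of $\Gamma_p$ fixing $g\langle Z_0\rangle$ are those in $\{\pm1\}$. For such $g$ we have $B_{k,\tau}(g)\to\tau(1)$, by dominated convergence. Let $B_k$ be the function attached to the unit of the Hecke algebra. It is non-negative, it tends to $1$ almost everywhere, and its integral tends to $1$. So $B_k\to1$ in $L^1$, by Scheff\'e's lemma. Since $|B_{k,\tau}|\leq\|\tau\|_1B_k$, we also have $B_{k,\tau}\to\tau(1)$ in $L^1$. Integrating gives the claim.
\end{proof}

\begin{theorem}\label{almostall}
Let $S$ be any even positive definite matrix of rank $n$. As $k\to\infty$ through even integers, a proportion tending to $1$ of the forms $F\in\mathcal E_k$ satisfy
\[
A(\lambda)\ll_FQ(\lambda)^{\frac k2-\frac{n-22}{64}}\qquad\text{for all }\lambda\in L_0^*\cap\mathcal P_S.
\]
If $n\geq50$, a proportion tending to $1$ of them have $\delta(F)>1/2$.
\end{theorem}
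\begin{proof}
The Satake parameters of unitary spherical representations form a compact set. By the Stone--Weierstrass theorem, the Hecke algebra is dense in the continuous functions on it. Proposition \ref{plancherel} therefore says that the parameters of the $F\in\mathcal E_k$ become equidistributed with respect to the spherical Plancherel measure. This measure is supported on the tempered parameters \cite[Chapter V]{Mac}, which lie in the open set $\nu_p<3$. The Theorem now follows from Corollary \ref{twosided}.
\end{proof}

\end{document}
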